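\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage{enumitem}
\usepackage{microtype}
\newenvironment{enumerate-(a)}{\begin{enumerate}[label={\upshape (\alph*)}, leftmargin=2pc]}{\end{enumerate}}
\newenvironment{enumerate-(i)}{\begin{enumerate}[label={\upshape (\roman*)}, leftmargin=2pc]}{\end{enumerate}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\markdef}[1]{\textbf{#1}}
\newcommand{\setof}[2]{\left\{ #1 \mid #2 \right\}}
\newcommand{\pre}[2]{\prescript{#1}{}{#2}}
\newcommand{\symdif}{\mathbin{\triangle}}
\newcommand{\Clop}{\mathrm{Clop}}
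\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\CH}{\mathsf{CH}}
\usepackage{hyperref}

\title[Density and lifting for Maharam submeasures]{The Density and Lifting Theorems Fail for Maharam Submeasures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A lower density chooses one set from each class of measurable sets modulo null sets, in a way that respects finite intersections.
The Lebesgue Density Theorem provides one for Lebesgue measure, and the von Neumann--Maharam lifting theorem provides one for every complete finite measure.
We prove in \( \ZFC \) that this does not extend to continuous submeasures: there is a Radon submeasure on the Cantor cube of weight \( \aleph_3 \) that has no lower density, and hence no lifting.
This answers a question of Fremlin.
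Under the Continuum Hypothesis the weight \( \aleph_3 \) is the least possible.
The example comes from a construction that attaches to each \( 3 \)-uniform hypergraph a continuous submeasure on a space of sequences of graphs, so that the triangles which are null are exactly the triples of the hypergraph.
\end{abstract}
\maketitle

\section{Introduction}

Let \( \mu \) be the coin-tossing measure on the Cantor space \( \pre{\omega}{2} \), and let \( \Phi(A) \) be the set of points at which a measurable set \( A \) has density \( 1 \).
By the Lebesgue Density Theorem, \( \Phi \) picks a representative from each class of the measure algebra.
It does so coherently, since \( \Phi(A \cap B) = \Phi(A) \cap \Phi(B) \).
Andretta and Camerlo~\cite{AC} showed that these representatives meet every Wadge degree inside \( \boldsymbol{\Pi}^0_3 \).
Here we ask how much of the notion of measure is needed for such an operator to exist at all.

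Suppose \( \Sigma \) is a \( \sigma \)-algebra of subsets of \( X \) and \( \mathcal{N} \) is a proper \( \sigma \)-ideal of \( \Sigma \), and write \( A \equiv B \) for \( A \symdif B \in \mathcal{N} \).
A \markdef{lower density} is a map \( \theta \colon \Sigma \to \Sigma \) with \( \theta(\emptyset) = \emptyset \) and \( \theta(X) = X \) such that
\[
\theta(A) \equiv A , \qquad A \equiv B \Rightarrow \theta(A) = \theta(B) , \qquad \theta(A \cap B) = \theta(A) \cap \theta(B) .
\]
If \( \theta \) also preserves complements it is called a \markdef{lifting}.
For measures the existence problem was settled by von Neumann~\cite{vN} and Maharam~\cite{Mah58}.

\begin{theorem}[The lifting theorem]\label{th:lifting}
Every nonzero, finite, complete measure has a lifting.
\end{theorem}

The meager ideal of a Polish space also has a lower density.
M\"uller, Schlicht, Schrittesser and Weinert~\cite{MSSW} proved density theorems for several other ccc ideals, and proposed to locate the line between the ideals that have a good notion of density point and those that do not.
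The countable chain condition alone does not guarantee a lifting: Shelah~\cite{Sh98} constructed a \( \sigma \)-algebra and a \( \sigma \)-ideal closed under subsets whose quotient is ccc and has none.

The ideals that come closest to the null ideals of measures are those introduced by Maharam~\cite{Mah47}.
A \markdef{submeasure} on an algebra of sets is a monotone, subadditive function \( \nu \) with values in \( [0,\infty) \) such that \( \nu(\emptyset) = 0 \).
A submeasure on a \( \sigma \)-algebra is \markdef{continuous}, or a \markdef{Maharam submeasure}, if \( \nu(A_n) \to 0 \) whenever \( A_n \) decreases to \( \emptyset \).
It is \markdef{Radon} if, in addition, it is complete, it is defined on all Borel subsets of a Hausdorff space, and every \( A \) in its domain contains compact sets \( K \) with \( \nu(A \setminus K) \) arbitrarily small; see~\cite[\S 496]{Fr}.
The quotient by the null ideal of a continuous submeasure is complete, ccc, and weakly distributive, and it is consistent that these three properties characterize such quotients~\cite{BJP,Ve}.
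It took almost sixty years to show that the quotient need not be a measure algebra.
This was done by Talagrand~\cite{Ta}, building on work of Roberts~\cite{Ro} and Farah~\cite{Fa}; further examples are in~\cite{PV}.

Much of measure theory carries over to this setting, and Fremlin~\cite[539Z]{Fr} asks whether the lifting theorem does: must every nonzero Radon submeasure have a lifting?
We show that the answer is negative, with no additional set-theoretic hypothesis.

\begin{theorem}\label{th:main}
There is a nonzero Radon submeasure on \( \pre{\omega_3}{2} \) that has no lower density.
In particular it has no lifting.
\end{theorem}

No definability assumption is made on the lower density.
In fact intersections of three closed sets already provide the obstruction.
Write \( [V]^n \) for the set of \( n \)-element subsets of \( V \).
For a triple \( \tau \in [V]^3 \), let \( \partial\tau = [\tau]^2 \) be the set of its three sides.

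\begin{theorem}\label{th:triangles}
There are a nonzero Radon submeasure on \( \pre{\omega_3}{2} \) and closed sets \( C_e \), for \( e \in [\omega_3]^2 \), such that:
\begin{enumerate-(a)}
\item \( \bigcap_{e \in \partial\tau} C_e \) is null for every \( \tau \in [\omega_3]^3 \);
\item whenever \( A_e \equiv C_e \) for all \( e \), there is \( \tau \in [\omega_3]^3 \) with \( \bigcap_{e \in \partial\tau} A_e \neq \emptyset \).
\end{enumerate-(a)}
\end{theorem}

This is the failure of an infinitary triangle removal lemma.
For measures, the link between removal lemmas and the Lebesgue Density Theorem goes back to Elek and Szegedy~\cite{ES}.
Theorem~\ref{th:triangles} also rules out any analogue of the density topology.

\begin{corollary}\label{cor:topology}
For the submeasure of Theorem~\ref{th:triangles} there is no topology whose meager sets are the null sets and whose sets with the property of Baire are the measurable sets.
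\end{corollary}

The cardinal \( \omega_3 \) cannot be lowered in \( \ZFC \).
This follows from the classical argument of von Neumann and Stone~\cite{vNS}, as extended by Mokobodzki~\cite{Mo}.

\begin{proposition}\label{prop:CH}
Assume \( \CH \).
Every nonzero Radon submeasure on a space of weight at most \( \aleph_2 \) has a lifting.
\end{proposition}

We do not know whether \( \ZFC \) alone gives a lifting for every nonzero Radon submeasure on the Cantor space.

Theorems~\ref{th:main} and~\ref{th:triangles} are deduced from a general existence theorem.
A \markdef{graph} on \( V \) is a subset of \( [V]^2 \), and a \markdef{hypergraph} on \( V \) is a subset of \( [V]^3 \).
Let \( X_V \) be the space of all sequences \( x = (x_j)_{j \in \omega} \) of graphs on \( V \), identified with the Cantor cube on the set of coordinates \( [V]^2 \times \omega \).
We think of \( j \) as time, and we put
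\[
C_e = \setof{x \in X_V}{\forall j \, ( e \in x_j )} , \qquad C_\tau = \bigcap_{e \in \partial\tau} C_e .
\]
A set \( A \subseteq X_V \) is \markdef{supported by} \( S \subseteq V \) if membership in \( A \) depends only on the coordinates in \( [S]^2 \times \omega \).

\begin{theorem}\label{th:hypergraph}
To each hypergraph \( \HH \) on each set \( V \) one can attach a nonzero continuous submeasure \( \nu_\HH \) on the Baire subsets of \( X_V \) so that:
\begin{enumerate-(a)}
\item\label{hyp-a} \( \nu_\HH(C_\tau) = 0 \) if \( \tau \in \HH \), and \( \nu_\HH(C_\tau) \geq 4/5 \) if \( \tau \in [V]^3 \setminus \HH \);
\item\label{hyp-b} if \( \HH \cap [S]^3 = \HH' \cap [S]^3 \), then \( \nu_\HH \) and \( \nu_{\HH'} \) agree on the Baire sets supported by \( S \);
\item\label{hyp-c} the completion of \( \nu_\HH \) is Radon.
\end{enumerate-(a)}
\end{theorem}

Thus a null triangle can be made large without changing the submeasure of any set whose support omits one of its vertices.
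The free set theorem of Kuratowski~\cite{Ku} then yields Theorem~\ref{th:triangles}.

By Theorem~\ref{th:lifting}, our example does not have the same null sets as any finite measure.
So it is also a counterexample to Maharam's problem, and its construction does not rely on Talagrand's theorem.
It does use the main ideas of~\cite{Ro,Fa,Ta}:
\begin{itemize}[leftmargin=2pc]
\item a set is declared small when it misses a ``hole'' in each of many disjoint intervals of time;
\item the size of a hole is measured at the next level of a hierarchy;
\item halving the weight of such a set corresponds to a large increase in the number of its holes;
\item exhaustivity comes from a dichotomy for the union of a disjoint sequence.
\end{itemize}
In those papers the past at any given time has finitely many possible values, and a hole is required above each of them.
Here each \( x_j \) is an infinite graph and the small sets may refer to any of its edges, so a different notion of hole is needed.
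We test holes against sets of pasts of not too small measure, each accompanied by a finite graph that must be present at the next instant.
A bounded chain condition for these tests takes the place of finiteness.

\subsection*{Plan of the paper}
Sections~\ref{sec:notation} and~\ref{sec:easy} contain the notation and some preliminary lemmas.
The submeasure is defined on clopen sets in Section~\ref{sec:construction}.
Section~\ref{sec:lower} shows that it does not vanish, and Section~\ref{sec:exhaustive} shows that it is exhaustive.
Theorems~\ref{th:hypergraph}, \ref{th:triangles} and~\ref{th:main} and Corollary~\ref{cor:topology} are proved in Section~\ref{sec:proofs}, and Proposition~\ref{prop:CH} in Section~\ref{sec:CH}.

\section{Notation}\label{sec:notation}

An \markdef{interval} is a nonempty set of natural numbers of the form \( [m,n) \), and \( I < J \) means that every element of \( I \) is below every element of \( J \).
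We call \( n \) the \markdef{end} of \( [m,n) \).

The coin-tossing measure on \( X_V \) is denoted by \( \mu \).
We write \( \Clop \) for the algebra of clopen subsets of \( X_V \), and \( \Clop_n \) for the algebra of clopen sets that depend only on \( x_0, \dots, x_{n-1} \).
The \markdef{Baire sets} are the members of the \( \sigma \)-algebra generated by \( \Clop \).
A clopen set is supported by a finite set of vertices, and a Baire set by a countable one.
A \markdef{flip} is a homeomorphism of a Cantor cube that changes the value of one coordinate and leaves the others alone.

For a pair \( e \) and a triple \( \tau \) let
\[
B_j(e) = \setof{x}{e \in x_j \text{ and } e \notin x_{j+1}} , \qquad
T_j(\tau) = \setof{x}{\partial\tau \subseteq x_j} .
\]
Then
\begin{equation}\label{eq:Ctau}
C_\tau = \bigcap_j T_j(\tau) , \qquad
T_0(\tau) \subseteq C_\tau \cup \bigcup_j \bigcup_{e \in \partial\tau} B_j(e) .
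\end{equation}

A submeasure \( \nu \) is \markdef{exhaustive} if \( \nu(E_i) \to 0 \) for every sequence of pairwise disjoint sets \( E_i \).
A continuous submeasure is exhaustive, countably subadditive, and continuous along monotone sequences.
In particular, every family of pairwise disjoint non-null sets is countable.

\section{Easy facts}\label{sec:easy}

\subsection{Submeasures on Cantor cubes}

The first lemma is standard.

\begin{lemma}\label{lem:extension}
An exhaustive submeasure \( \nu \) on the clopen subsets of a Cantor cube has a unique extension to a continuous submeasure on the Baire sets.
Given a Baire set \( A \) and \( \varepsilon > 0 \), there are a countable intersection \( K \) and a countable union \( O \) of clopen sets such that \( K \subseteq A \subseteq O \) and \( \nu(O \setminus K) < \varepsilon \).
\end{lemma}

\begin{proof}
The completion of the clopen algebra for the pseudometric \( \nu(A \symdif B) \) is a complete Boolean algebra, on which \( \nu \) induces a continuous submeasure~\cite[393H]{Fr}.
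By the Loomis--Sikorski theorem, the Baire sets form the free \( \sigma \)-complete Boolean algebra generated by the coordinates~\cite{Si}.
Hence the canonical map from the clopen algebra to its completion extends to a \( \sigma \)-homomorphism on the Baire sets, and this gives the extension.

For any continuous extension, the sets \( A \) with the stated approximation property form a \( \sigma \)-algebra containing the clopen sets.
So all Baire sets have that property, and uniqueness follows.
\end{proof}

The \markdef{completion} of \( \nu \) is its natural extension to the sets that lie between two Baire sets with null difference.
The next argument is the usual proof of Kakutani's theorem on product measures.

\begin{lemma}\label{lem:Radon}
Let \( \nu \) be a continuous submeasure on the Baire subsets of a Cantor cube, and suppose that flips map null sets to null sets.
Then the completion of \( \nu \) is Radon.
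\end{lemma}

\begin{proof}
By Lemma~\ref{lem:extension} we only have to show that every open set \( U \) is in the domain of the completion.
By the countable chain condition there is a countable union \( U_0 \) of clopen subsets of \( U \) such that \( W \setminus U_0 \) is null for every clopen \( W \subseteq U \).
Let \( Z \) be the complement of \( U_0 \), and let \( J \) be a countable set of coordinates on which \( Z \) depends.
Let \( N \) be the union of the null sets of the form \( Z \cap W \), where \( W \) is a basic clopen set depending only on \( J \).
Then \( N \) is a null Baire set, and it is enough to check that \( U \cap Z \subseteq N \).

A point of \( U \cap Z \) has a basic neighborhood \( W \cap W' \subseteq U \), where \( W \) depends only on \( J \) and \( W' \) depends only on finitely many coordinates outside \( J \).
The set \( Z \cap W \cap W' \) is null.
Its finitely many images under compositions of flips of these coordinates cover \( Z \cap W \).
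Hence \( Z \cap W \) is null, and the point is in \( N \).
\end{proof}

\subsection{Three combinatorial lemmas}

The first is a form of Roberts' selection lemma; see~\cite[Section 2]{Ta}.

\begin{lemma}\label{lem:Roberts}
Given \( t \) lists, each consisting of at least \( t \) pairwise disjoint intervals, one can choose an interval from each list so that the chosen intervals are pairwise disjoint.
\end{lemma}

\begin{proof}
Among the first intervals of the lists choose one with least end.
Discard its list, and discard the first interval of every other list.
All the remaining intervals come after the chosen one, so induction applies.
\end{proof}

The second is a case of the free set theorem~\cite{Ku}.

\begin{lemma}\label{lem:free}
If \( S_e \subseteq \omega_3 \) is countable for each \( e \in [\omega_3]^2 \), then there is \( \tau \in [\omega_3]^3 \) such that \( \tau \nsubseteq S_e \) for all \( e \in \partial\tau \).
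\end{lemma}

\begin{proof}
Choose \( w \in \omega_3 \setminus \omega_2 \) outside all \( S_e \) with \( e \subseteq \omega_2 \).
Then choose \( v \in \omega_2 \setminus \omega_1 \) outside all \( S_{\{u,w\}} \) with \( u \in \omega_1 \).
Finally choose \( u \in \omega_1 \setminus S_{\{v,w\}} \), and let \( \tau = \{u,v,w\} \).
\end{proof}

In the third, ``compatibility'' is any reflexive and symmetric relation on a set.
We say that \( \TT \) \markdef{dominates} \( \Ss \) if every member of \( \Ss \) is compatible with some member of \( \TT \).

\begin{lemma}\label{lem:domination}
Suppose that among any \( L+1 \) elements two are compatible, and let \( \Ss_0 \supseteq \Ss_1 \supseteq \cdots \).
Then there is \( s_0 \) such that, for every \( s \geq s_0 \), some subset of \( \Ss_s \) of size at most \( L \) dominates \( \Ss_{s_0} \).
\end{lemma}

\begin{proof}
Otherwise there are \( r_0 \leq r_1 \leq \dots \leq r_{L+1} \) such that no subset of \( \Ss_{r_{i+1}} \) of size at most \( L \) dominates \( \Ss_{r_i} \).
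For \( i = L, L-1, \dots, 0 \) choose \( \sigma_i \in \Ss_{r_i} \) incompatible with all of \( \sigma_{i+1}, \dots, \sigma_L \).
This is possible because these are at most \( L \) members of \( \Ss_{r_{i+1}} \).
We obtain \( L+1 \) pairwise incompatible elements, a contradiction.
\end{proof}

\section{The construction}\label{sec:construction}

Throughout Sections~\ref{sec:construction}--\ref{sec:exhaustive} a hypergraph \( \HH \) on a set \( V \) is fixed, and \( X = X_V \).
A graph \( g \) is \markdef{legal} if \( \partial\tau \nsubseteq g \) for all \( \tau \in \HH \).

We use the following constants.
For \( j \in \omega \) let
\begin{gather*}
\Lambda_j = 16^j , \qquad \beta_j = 16^{-j-1} , \qquad R_j = 4\Lambda_j^2 , \\
p_j = \Lambda_j / \beta_j , \qquad \gamma_j = \beta_j / p_j^3 , \qquad q_j = 2p_j + 6\Lambda_j/\gamma_j ,
\end{gather*}
and define by recursion
\[
\delta_0 = 1 , \qquad \eta_j = \frac{\delta_j^2 \, 2^{-q_j}}{8\Lambda_j} , \qquad \delta_{j+1} = \beta_j \, \eta_j \, 2^{-p_j} .
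\]

\subsection{States}

\begin{definition}
A \markdef{state at time \( m \)} is a pair \( \sigma = (A,g) \), where \( A \in \Clop_m \) and \( g \) is a legal graph, such that
\[
\mu(A) \geq \delta_m \quad\text{and}\quad |g| \leq p_m .
\]
If we only require \( \mu(A) \geq \delta_m^2/2 \) and \( |g| \leq 2p_m \), then \( \sigma \) is a \markdef{weak state}.
In either case let
\[
[\sigma] = \setof{x \in A}{g \subseteq x_m} .
\]
Two states \( (A,g) \) and \( (A',g') \) at time \( m \) are \markdef{compatible} if \( (A \cap A', g \cup g') \) is a weak state.
\end{definition}

Every state is a weak state, and \( [\sigma] \) is a nonempty member of \( \Clop_{m+1} \).
If \( \sigma \) and \( \sigma' \) are compatible, the resulting weak state \( \rho \) satisfies \( [\rho] = [\sigma] \cap [\sigma'] \).

\begin{lemma}\label{lem:cc}
For every \( m \) there is \( L \) such that among any \( L+1 \) states at time \( m \) two are compatible.
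\end{lemma}

\begin{proof}
Fix an integer \( t \geq 2/\delta_m \).
Let \( V(g) \) be the set of endpoints of the edges of \( g \); for the graph of a state it has at most \( 2p_m \) elements.
Apply the sunflower lemma of Erd\H{o}s and Rado~\cite{ER}, with repetitions allowed, and then the pigeonhole principle.
If \( L \) is large enough, any \( L+1 \) states include \( t \) states \( (A_i,g_i) \) for which there is a set \( S \) such that
\[
V(g_i) \cap V(g_{i'}) = S \quad\text{and}\quad g_i \cap [S]^2 = g_{i'} \cap [S]^2 \qquad (i \neq i').
\]

Each \( g_i \cup g_{i'} \) is legal.
Indeed, none of its edges joins \( V(g_i) \setminus S \) to \( V(g_{i'}) \setminus S \).
So a triple with all its sides in \( g_i \cup g_{i'} \) is contained in one of the two vertex sets, say in \( V(g_i) \).
Any of its sides that belongs to \( g_{i'} \) is then contained in \( S \), and hence belongs to \( g_i \).

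Now let \( a = \sum_i \mu(A_i) \), so that \( a \geq t\delta_m \geq 2 \).
By the Cauchy--Schwarz inequality,
\[
\sum_{i \neq i'} \mu(A_i \cap A_{i'}) \geq a^2 - a \geq t^2\delta_m^2/2 .
\]
Hence \( \mu(A_i \cap A_{i'}) \geq \delta_m^2/2 \) for some \( i \neq i' \).
\end{proof}

\subsection{Generators and holes}

A \markdef{generator} is a clopen set together with some additional data, which include an interval, its \markdef{span}, and a nonnegative real, its \markdef{weight}.
The same set may underlie several generators.
There are two kinds of generators, basic generators and pieces.

\begin{definition}
The \markdef{basic generators} are, for each \( j \in \omega \):
\begin{enumerate-(i)}
\item the sets \( B_j(e) \) for \( e \in [V]^2 \), with span \( [j,j+2) \) and weight \( \beta_j \);
\item the sets \( T_j(\tau) \) for \( \tau \in \HH \), with span \( [j,j+1) \) and weight \( \gamma_j \);
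\item the sets \( Z \in \Clop_{j+1} \), with span \( [j,j+1) \) and weight \( \mu(Z)/\eta_j \).
\end{enumerate-(i)}
\end{definition}

Each piece will have a \markdef{level} \( k \geq 1 \).
A \markdef{\( k \)-family in \( I \)} is a finite family \( \CC \) of generators whose spans are contained in \( I \) and whose pieces all have level at least \( k \).
Here \( I \) is an interval or a set of the form \( [m,\infty) \).
The weight \( w(\CC) \) is the sum of the weights of the members of \( \CC \).

\begin{definition}\label{def:hole}
Let \( 1 \leq k < m < n \).
A set \( H \in \Clop_n \) is a \markdef{\( k \)-hole on \( [m,n) \)} if, for every state \( \sigma \) at time \( m \), no \( (k+1) \)-family in \( [m,n) \) of weight at most \( 4\Lambda_k \) covers \( H \cap [\sigma] \).

Let \( 1 \leq d \leq 8k \) and \( r = R_k^d \).
A \markdef{piece of level \( k \) and order \( d \)} is given by intervals \( I_1 < \dots < I_r \) and, for each \( i \), a \( k \)-hole \( H_i \) on \( I_i \).
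Its underlying set is
\[
X \setminus (H_1 \cup \dots \cup H_r) ,
\]
its span is the least interval containing all the \( I_i \), and its weight is \( \Lambda_k 2^{-d} \).
\end{definition}

A piece has at least two intervals.
Therefore the holes on \( [m,n) \) are defined in terms of holes on strictly shorter intervals, and Definition~\ref{def:hole} is a recursion on \( n-m \).

We record three properties of generators.
\begin{enumerate}[label={\upshape (G\arabic*)}, leftmargin=3pc]
\item\label{G1} A generator whose span has end \( n \) belongs to \( \Clop_n \).
\item\label{G2} A piece of level \( k \) has weight at least \( 1/\Lambda_k \), with equality when its order is \( 8k \).
\item\label{G3} A piece of level \( l > k \) and weight at most \( 4\Lambda_k \) has order \( d \geq 2 \).
Any \( R_l^{d-1} \) of its holes define a piece of level \( l \) that contains it and has twice its weight.
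We call such a piece a \markdef{truncation}.
\end{enumerate}

\begin{definition}\label{def:nu}
For \( E \in \Clop \), let \( \nu(E) \) be the infimum of the weights of the finite families of generators that cover \( E \).
\end{definition}

As \( X \) is itself a basic generator, \( \nu \) is finite, and it is clearly a submeasure.

\subsection{A single instant of time}

The next two lemmas account for the choice of the constants.

\begin{lemma}\label{lem:onestep}
If \( \sigma \) is a weak state at time \( m \), then no family of generators with span \( [m,m+1) \) and of total weight at most \( 2\Lambda_m \) covers \( [\sigma] \).
\end{lemma}

\begin{proof}
Let \( \sigma = (A,g) \).
Such a family consists of at most \( 2\Lambda_m/\gamma_m \) sets \( T_m(\tau) \) with \( \tau \in \HH \), together with sets \( Z \) of total measure at most \( 2\Lambda_m\eta_m \).
Let \( F \) be the union of \( g \) and of \( \partial\tau \) for these triples \( \tau \).
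Then \( |F| \leq q_m \).
The set
\[
Y = \setof{x \in A}{x_m \cap F = g} \subseteq [\sigma]
\]
misses each of these \( T_m(\tau) \), because \( g \) is legal.
Since \( A \) is independent of \( x_m \),
\[
\mu(Y) \geq \delta_m^2 \, 2^{-q_m}/2 = 4\Lambda_m\eta_m .
\]
So the sets \( Z \) do not cover \( Y \).
\end{proof}

\begin{lemma}\label{lem:restart}
Let \( Y \in \Clop_{j+1} \) and let \( P \) be a set of at most \( p_j \) pairs.
At least one of the following holds:
\begin{enumerate-(a)}
\item\label{restart-a} \( Y \) is covered by basic generators with span \( [j,j+1) \) and of total weight at most \( 2\beta_j \);
\item\label{restart-b} there is a state \( \rho \) at time \( j+1 \) such that \( [\rho] \subseteq Y \setminus \bigcup_{e \in P} B_j(e) \).
\end{enumerate-(a)}
\end{lemma}

\begin{proof}
For \( g \subseteq P \) let \( Y_g = \setof{x \in Y}{x_j \cap P = g} \).
If \( \mu(Y_g) \geq \delta_{j+1} \) for some legal \( g \), then \( \rho = (Y_g,g) \) witnesses~\ref{restart-b}.

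Otherwise the union \( Z \) of the sets \( Y_g \) with \( g \) legal has measure at most \( 2^{p_j}\delta_{j+1} = \beta_j\eta_j \), so it is a generator of weight at most \( \beta_j \).
The rest of \( Y \) is covered by the sets \( T_j(\tau) \) with \( \tau \in \HH \) and \( \partial\tau \subseteq P \).
There are at most \( p_j^3 \) of them, and \( p_j^3\gamma_j = \beta_j \).
\end{proof}

\section{The lower bound}\label{sec:lower}

\begin{proposition}\label{prop:lower}
Let \( k \leq m \) and let \( \sigma \) be a weak state at time \( m \).
No \( k \)-family in \( [m,\infty) \) of weight at most \( \Lambda_k \) covers \( [\sigma] \).
\end{proposition}

\begin{proof}
Since families are finite, we may fix \( N \) and prove the statement for \( k \leq m \leq N \) and families whose spans are contained in \( [m,N) \).
We use downward induction on \( k \).
If \( m = N \), the family is empty while \( [\sigma] \) is not.
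This disposes of the case \( k = N \).
Suppose now that \( k \leq m < N \), that the statement holds for \( k+1 \), and that \( \CC \) is a \( k \)-family in \( [m,N) \) with \( w(\CC) \leq \Lambda_k \).

\smallskip
\emph{Cutting time into blocks.}
Let \( t \) be the number of pieces of level exactly \( k \) in \( \CC \).
By~\ref{G2} we have \( t \leq \Lambda_k^2 \), and so each of these pieces has at least \( R_k \geq t+1 \) intervals.
Discard the first interval of each and apply Lemma~\ref{lem:Roberts}.
This selects one interval from each piece, so that the selected intervals are pairwise disjoint and contained in \( [m+1,N) \).

Together with \( [m,m+1) \) and the maximal gaps that remain, the selected intervals partition \( [m,N) \) into \( b \leq 2t+2 \) consecutive \emph{blocks}
\[
I_i = [m_i,m_{i+1}) \qquad (i < b), \qquad m_0 = m , \quad m_1 = m+1 .
\]
If \( I_i \) is a selected interval, let \( H_i \) be the corresponding \( k \)-hole.
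Otherwise let \( H_i = X \).

\smallskip
\emph{Distributing the other generators.}
Consider a piece in \( \CC \) of level \( l > k \) and order \( d \).
By~\ref{G3}, \( d \geq 2 \).
At most \( b-1 \) of its \( R_l^d \) intervals meet more than one block.
Since \( b \leq R_l \),
\[
b\,(R_l^{d-1} - 1) + (b-1) < R_l^d ,
\]
so some block contains \( R_l^{d-1} \) of its intervals.
Assign the corresponding truncation to that block.
This block is not \( I_0 \), which has only one element.

Let \( \CC_i \) consist of the truncations assigned to \( I_i \) and of the basic generators in \( \CC \) whose span is contained in \( I_i \).
Then \( \CC_i \) is a \( (k+1) \)-family in \( I_i \), with \( w(\CC_i) \leq 2\Lambda_k \) and \( w(\CC_0) \leq \Lambda_k \).

The only basic generators of \( \CC \) that are not in any \( \CC_i \) are of the form \( B_{m_{i+1}-1}(e) \).
Let \( P_i \) be the set of pairs \( e \) such that \( B_{m_{i+1}-1}(e) \in \CC \).
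As \( m_{i+1} - 1 \geq k \), we have
\[
|P_i| \leq \Lambda_k/\beta_{m_{i+1}-1} \leq p_{m_{i+1}-1} .
\]

\smallskip
\emph{Crossing the blocks.}
Starting from \( \sigma_0 = \sigma \), we construct states \( \sigma_{i+1} \) at times \( m_{i+1} \) such that
\begin{equation}\label{eq:walk}
[\sigma_{i+1}] \subseteq \bigl( [\sigma_i] \cap H_i \bigr) \setminus \Bigl( \bigcup \CC_i \cup \bigcup_{e \in P_i} B_{m_{i+1}-1}(e) \Bigr) .
\end{equation}
Suppose \( \sigma_i \) has been constructed.
No \( (k+1) \)-family in \( I_i \) of weight at most \( w(\CC_i) + 1 \) covers \( [\sigma_i] \cap H_i \), for one of three reasons.
\begin{itemize}[leftmargin=2pc]
\item If \( i = 0 \), this follows from Lemma~\ref{lem:onestep}, as \( \Lambda_k + 1 \leq 2\Lambda_m \).
\item If \( I_i \) is a selected interval, it follows from the definition of a \( k \)-hole, as \( \sigma_i \) is a state and \( 2\Lambda_k + 1 \leq 4\Lambda_k \).
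\item Otherwise it follows from the inductive hypothesis, as \( m_i \geq k+1 \) and \( 2\Lambda_k + 1 \leq \Lambda_{k+1} \).
\end{itemize}
The set \( Y = ([\sigma_i] \cap H_i) \setminus \bigcup \CC_i \) is in \( \Clop_{m_{i+1}} \) by~\ref{G1}.
By what we have just seen, alternative~\ref{restart-a} of Lemma~\ref{lem:restart} fails for \( Y \) and \( P_i \).
Alternative~\ref{restart-b} then provides \( \sigma_{i+1} \).

By~\eqref{eq:walk}, any point of \( [\sigma_b] \) is in \( [\sigma] \) and avoids every basic generator of \( \CC \).
It avoids each piece of level \( k \) because it lies in one of its holes.
It avoids each piece of higher level because it avoids one of its truncations.
So \( \CC \) does not cover \( [\sigma] \).
\end{proof}

\begin{corollary}\label{cor:values}
For all \( j \), all pairs \( e \), and all \( \tau \in \HH \),
\[
\nu(B_j(e)) \leq \beta_j \quad\text{and}\quad \nu(T_j(\tau)) \leq \gamma_j .
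\]
Moreover \( \nu(X) \geq 1 \), and \( \nu(T_0(\tau)) \geq 1 \) for every \( \tau \in [V]^3 \setminus \HH \).
\end{corollary}

\begin{proof}
The upper bounds hold by definition.
For the lower bounds apply Proposition~\ref{prop:lower}, with \( k = m = 0 \), to the states \( (X,\emptyset) \) and \( (X,\partial\tau) \).
\end{proof}

\section{Exhaustivity}\label{sec:exhaustive}

In the next proposition the hole may depend on \( i \), but its interval may not.
The use of heads and dates in the proof is adapted from an argument of Farah; see~\cite[Section 3]{Ta}.

\begin{proposition}\label{prop:hole}
Let \( (E_i)_i \) be a sequence of pairwise disjoint clopen sets, let \( 1 \leq k < m \), and let \( \alpha > 0 \).
There is \( n > m \) such that, for all sufficiently large \( i \), some \( k \)-hole \( H \) on \( [m,n) \) satisfies \( \nu(E_i \cap H) \leq \alpha \).
\end{proposition}

\begin{proof}
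Put \( U_s = E_0 \cup \dots \cup E_s \).
Let \( \Ss_s \) be the set of states \( \sigma \) at time \( m \) such that \( U_s \cap [\sigma] \) is covered by a \( (k+1) \)-family in \( [m,\infty) \) of weight at most \( 4\Lambda_k \).
The sets \( \Ss_s \) decrease with \( s \).
By Lemmas~\ref{lem:cc} and~\ref{lem:domination}, there are \( L \) and \( s_0 \) such that for each \( s \geq s_0 \) some \( \TT_s \subseteq \Ss_s \) of size at most \( L \) dominates \( \Ss_{s_0} \).
For each \( \sigma \in \TT_s \) fix a family \( \CC_{s,\sigma} \) witnessing that \( \sigma \in \Ss_s \).

To each generator \( G \in \CC_{s,\sigma} \) we associate its \markdef{head} \( G^- \).
If \( G \) is basic then \( G^- = G \).
If \( G \) is a piece of level \( l \) and order \( d \), then \( G^- \) is the truncation given by its first \( R_l^{d-1} \) holes; see~\ref{G3}.
In both cases \( G \subseteq G^- \), and the weight of \( G^- \) is at most twice that of \( G \).
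The \markdef{date} of \( G \) is the end of the span of \( G^- \).

Let \( w_s(r) \) be the sum, over \( \sigma \in \TT_s \), of the total weight of the members of \( \CC_{s,\sigma} \) with date \( r \).
Then \( \sum_r w_s(r) \leq 4L\Lambda_k \).
By a diagonal argument there is an infinite set \( Q \) of indices \( s \geq s_0 \) along which \( w_s(r) \) converges, for every \( r \), to a limit \( w_\infty(r) \).
As \( \sum_r w_\infty(r) \leq 4L\Lambda_k \), we can choose \( n > m \) so that
\[
U_{s_0} \in \Clop_n , \qquad \sum_{r > n} w_\infty(r) < \frac{\alpha}{4} , \qquad 2L\beta_n \leq \frac{\alpha}{2} .
\]
We show that this \( n \) works for every \( i > s_0 \).

Given such an \( i \), choose \( n' > n \) with \( E_i \in \Clop_{n'} \).
Then choose \( s \in Q \) such that \( s \geq i \) and
\begin{equation}\label{eq:middle}
\sum_{n < r \leq n'} w_s(r) < \frac{\alpha}{4} .
\end{equation}
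For \( \sigma \in \TT_s \), let \( D_\sigma \) be the union of the heads of the members of \( \CC_{s,\sigma} \) with date at most \( n \).
Let \( D'_\sigma \) be the union of the heads of those with date in \( (n,n'] \).
By~\ref{G1}, \( D_\sigma \in \Clop_n \) and \( D'_\sigma \in \Clop_{n'} \).
Define
\[
H = U_{s_0} \cup \bigcup_{\sigma \in \TT_s} \bigl( [\sigma] \setminus D_\sigma \bigr) \in \Clop_n .
\]

\begin{claim}
\( H \) is a \( k \)-hole on \( [m,n) \).
\end{claim}

\begin{proof}
Let \( \rho \) be a state at time \( m \), and let \( \CC \) be a \( (k+1) \)-family in \( [m,n) \) of weight at most \( 4\Lambda_k \).
If \( \rho \notin \Ss_{s_0} \), then \( \CC \) does not cover \( U_{s_0} \cap [\rho] \), which is a subset of \( H \cap [\rho] \).

If \( \rho \in \Ss_{s_0} \), then \( \rho \) is compatible with some \( \sigma \in \TT_s \).
The members of \( \CC \) and the heads that make up \( D_\sigma \) form a \( (k+1) \)-family in \( [m,\infty) \) of weight at most \( 12\Lambda_k \leq \Lambda_{k+1} \).
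Since \( k+1 \leq m \), Proposition~\ref{prop:lower} shows that this family does not cover \( [\rho] \cap [\sigma] \).
A point left uncovered is in \( H \cap [\rho] \) and not in \( \bigcup \CC \).
\end{proof}

For \( \sigma \in \TT_s \) let
\[
Y_\sigma = \bigl( E_i \cap [\sigma] \bigr) \setminus \bigl( D_\sigma \cup D'_\sigma \bigr) \in \Clop_{n'} .
\]

\begin{claim}
\( \nu(Y_\sigma) \leq 2\beta_n \).
\end{claim}

\begin{proof}
Let \( j = n'-1 \), and let \( P \) be the set of pairs \( e \) with \( B_j(e) \in \CC_{s,\sigma} \).
As \( j > k \), we have \( |P| \leq 4\Lambda_k/\beta_j \leq p_j \).
Apply Lemma~\ref{lem:restart} to \( Y_\sigma \) and \( P \).
Its first alternative gives \( \nu(Y_\sigma) \leq 2\beta_j \leq 2\beta_n \), so it is enough to refute the second.

Suppose then that \( \rho \) is a state at time \( n' \) with \( [\rho] \subseteq Y_\sigma \setminus \bigcup_{e \in P} B_j(e) \).
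Since \( s \geq i \), the set \( [\rho] \) is contained in \( U_s \cap [\sigma] \), so it is covered by \( \CC_{s,\sigma} \).
It misses the generators \( B_j(e) \) of \( \CC_{s,\sigma} \).
It also misses those with date at most \( n' \), because it misses their heads.
Hence it is covered by the remaining members of \( \CC_{s,\sigma} \).

Each remaining basic generator has its span in \( [n',\infty) \).
Consider a remaining piece, of level \( l \) and order \( d \).
Its date exceeds \( n' \), so all its intervals after the first \( R_l^{d-1} \) lie in \( [n',\infty) \).
There are at least \( R_l^{d-1} \) of these, so the piece has a truncation with span in \( [n',\infty) \).

Thus \( [\rho] \) is covered by a \( (k+1) \)-family in \( [n',\infty) \) of weight at most \( 8\Lambda_k \leq \Lambda_{k+1} \).
This contradicts Proposition~\ref{prop:lower}.
\end{proof}

As \( i > s_0 \), the set \( E_i \) is disjoint from \( U_{s_0} \).
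Therefore
\[
E_i \cap H \subseteq \bigcup_{\sigma \in \TT_s} \bigl( D'_\sigma \cup Y_\sigma \bigr) .
\]
By~\eqref{eq:middle} the heads making up the sets \( D'_\sigma \) have total weight less than \( \alpha/2 \).
Hence \( \nu(E_i \cap H) \leq \alpha/2 + 2L\beta_n \leq \alpha \).
\end{proof}

\begin{corollary}\label{cor:exhaustive}
The submeasure \( \nu \) is exhaustive.
\end{corollary}

\begin{proof}
Let \( (E_i)_i \) be pairwise disjoint clopen sets.
Fix \( k \geq 1 \), and put \( r = R_k^{8k} \) and \( \alpha = 1/(r\Lambda_k) \).
Applying Proposition~\ref{prop:hole} \( r \) times, we obtain
\[
k+1 = n_0 < n_1 < \dots < n_r
\]
such that for all large \( i \) there are \( k \)-holes \( H_1, \dots, H_r \) on the intervals \( [n_0,n_1), \dots, [n_{r-1},n_r) \), each meeting \( E_i \) in a set of submeasure at most \( \alpha \).
The complement of their union is a piece of level \( k \) and order \( 8k \), whose weight is \( 1/\Lambda_k \).
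So \( \nu(E_i) \leq 1/\Lambda_k + r\alpha = 2/\Lambda_k \) for all large \( i \).
As \( k \) is arbitrary, \( \nu(E_i) \to 0 \).
\end{proof}

\section{A submeasure without densities}\label{sec:proofs}

\subsection{Symmetries}

Let \( \nu \) be as in Definition~\ref{def:nu}.

\begin{lemma}\label{lem:symmetry}
\begin{enumerate-(a)}
\item\label{sym-a} The submeasure \( \nu \) is invariant under the action on \( X_V \) of the automorphisms of \( (V,\HH) \).
\item\label{sym-b} Let \( \pi \) be the flip of a coordinate \( (e,j) \).
If \( E \) is clopen and \( \nu(E) < \gamma_j \), then \( \nu(\pi[E]) \leq \nu(E) \).
\end{enumerate-(a)}
\end{lemma}

\begin{proof}
\ref{sym-a}
An automorphism preserves \( \mu \), the algebras \( \Clop_n \), and legality.
So it permutes the states and the basic generators.
By induction on the length of intervals it also permutes the holes and the pieces, preserving spans, levels and weights.

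\ref{sym-b}
The flip \( \pi \) preserves \( \mu \) and each \( \Clop_n \).
Hence it permutes the basic generators of the third kind, preserving spans and weights.
It fixes \( B_i(e') \) and \( T_i(\tau) \) when \( i > j \).
If \( (A,g) \) is a state at a time \( m > j \), then so is \( (\pi[A],g) \), and \( \pi \) maps \( [(A,g)] \) onto \( [(\pi[A],g)] \).
By induction on \( n-m \), it follows that \( \pi \) permutes the \( k \)-holes on \( [m,n) \) whenever \( m > j \).
The intervals of a piece of level \( k \) start after time \( k \), so \( \pi \) permutes the pieces of each given order and level \( k > j \).

A family of weight less than \( \gamma_j \) contains no generator \( B_i(e') \) or \( T_i(\tau) \) of the first two kinds with \( i \leq j \).
By~\ref{G2} it contains no piece of level at most \( j \).
Its image under \( \pi \) is therefore a family of generators of the same weight.
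\end{proof}

\subsection{Proof of Theorem~\ref{th:hypergraph}}

The holes of Definition~\ref{def:hole} refer to the whole hypergraph, so the submeasure of Definition~\ref{def:nu} has no evident reason to satisfy~\ref{hyp-b}.
We therefore carry out the construction only once, for a universal hypergraph, and transfer the result to all the others.

Let \( (M,\mathcal{M}) \) be the Fra\"{\i}ss\'e limit of the finite hypergraphs; see~\cite[Chapter 7]{Ho}.
Every countable hypergraph embeds in it as an induced subhypergraph, and every isomorphism between two of its finite induced subhypergraphs extends to an automorphism.
Let \( \nu \) be the submeasure of Definition~\ref{def:nu} for \( (M,\mathcal{M}) \).

Now let \( \HH \) be a hypergraph on an arbitrary set \( V \).
Suppose that \( S \subseteq V \) and that \( f \) embeds \( (S,\HH \cap [S]^3) \) in \( (M,\mathcal{M}) \).
Renaming the coordinates by \( f \) turns a clopen set \( E \subseteq X_V \) supported by \( S \) into a clopen set \( E^f \subseteq X_M \), and \( E \mapsto E^f \) is a Boolean embedding.
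Given a clopen \( E \), choose a finite such \( S \) and an embedding \( f \), and let
\[
\nu_\HH(E) = \nu(E^f) .
\]
This value does not depend on the choices.
Indeed, two choices \( (S,f) \) and \( (S',f') \) can both be compared with the restrictions of one embedding of \( S \cup S' \).
Two embeddings of the same finite set differ by an automorphism of \( (M,\mathcal{M}) \), so Lemma~\ref{lem:symmetry}\ref{sym-a} applies.

Countably many clopen sets have a common countable support, which can be embedded in \( (M,\mathcal{M}) \) by a single map.
Hence \( \nu_\HH \) is a submeasure, and it is exhaustive by Corollary~\ref{cor:exhaustive}.
The conclusions of Corollary~\ref{cor:values} and of Lemma~\ref{lem:symmetry}\ref{sym-b} involve finitely many vertices at a time, so they hold for \( \nu_\HH \) as well.
In particular \( \nu_\HH \) is nonzero.
Extend \( \nu_\HH \) to the Baire sets by Lemma~\ref{lem:extension}.

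\smallskip
\ref{hyp-a}
If \( \tau \in \HH \), then \( \nu_\HH(C_\tau) \leq \nu_\HH(T_j(\tau)) \leq \gamma_j \) for all \( j \), so \( C_\tau \) is null.
If \( \tau \notin \HH \), then~\eqref{eq:Ctau} gives
\[
\nu_\HH(C_\tau) \geq \nu_\HH(T_0(\tau)) - 3\sum_j \beta_j \geq 1 - \frac{3}{15} = \frac{4}{5} .
\]

\ref{hyp-b}
By definition, \( \nu_\HH \) and \( \nu_{\HH'} \) agree on the clopen sets supported by \( S \).
The Baire sets supported by \( S \) can be identified with the Baire subsets of \( X_S \).
So the two submeasures agree on them by the uniqueness in Lemma~\ref{lem:extension}.

\ref{hyp-c}
Let \( \pi \) be the flip of \( (e,j) \), let \( N \) be a null Baire set, and let \( 0 < \varepsilon < \gamma_j \).
By Lemma~\ref{lem:extension}, \( N \) is contained in the union of an increasing sequence of clopen sets of submeasure less than \( \varepsilon \).
Their images under \( \pi \) also have submeasure less than \( \varepsilon \), so \( \nu_\HH(\pi[N]) \leq \varepsilon \).
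Thus flips preserve null sets, and Lemma~\ref{lem:Radon} applies.
\qed

\subsection{Proofs of Theorems~\ref{th:triangles} and~\ref{th:main}}

\begin{proof}[Proof of Theorem~\ref{th:triangles}]
Let \( V = \omega_3 \) and \( \HH = [\omega_3]^3 \).
The space \( X_V \) is homeomorphic to \( \pre{\omega_3}{2} \).
By Theorem~\ref{th:hypergraph}, the completion of \( \nu_\HH \) is a nonzero Radon submeasure for which every \( C_\tau \) is null.

Suppose that \( A_e \equiv C_e \) for all \( e \in [\omega_3]^2 \).
By the definition of the completion, \( C_e \setminus A_e \) is contained in a null Baire set \( N_e \).
Let \( S_e \) be a countable set that supports \( N_e \).
By Lemma~\ref{lem:free} there is a triple \( \tau \) that is not contained in \( S_e \) for any \( e \in \partial\tau \).

Let \( \HH' = \HH \setminus \{\tau\} \).
For each \( e \in \partial\tau \), the hypergraphs \( \HH \) and \( \HH' \) have the same triples inside \( S_e \).
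Hence, by Theorem~\ref{th:hypergraph}\ref{hyp-b},
\[
\nu_{\HH'}(N_e) = \nu_\HH(N_e) = 0 .
\]
On the other hand \( \nu_{\HH'}(C_\tau) \geq 4/5 \) by Theorem~\ref{th:hypergraph}\ref{hyp-a}.
So some point of \( C_\tau \) avoids the three sets \( N_e \) with \( e \in \partial\tau \).
That point belongs to \( \bigcap_{e \in \partial\tau} A_e \).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Suppose that \( \theta \) is a lower density for the submeasure of Theorem~\ref{th:triangles}.
Then \( \theta(C_e) \equiv C_e \) for every pair \( e \), while for every triple \( \tau \)
\[
\bigcap_{e \in \partial\tau} \theta(C_e) = \theta(C_\tau) = \theta(\emptyset) = \emptyset .
\]
This contradicts Theorem~\ref{th:triangles}.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:topology}}

Suppose there is such a topology.
For a measurable set \( A \), let \( U(A) \) be the union of all open sets \( O \) such that \( O \setminus A \) is meager.
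By the Banach category theorem~\cite[Chapter 16]{Ox} and the property of Baire, \( U(A) \equiv A \).
Moreover \( U(A) \cap U(B) = U(A \cap B) \), and \( U(N) = U(\emptyset) \) is meager whenever \( N \) is meager.
The sets \( A_e = U(C_e) \setminus U(\emptyset) \) therefore contradict Theorem~\ref{th:triangles}.
\qed

\section{Liftings in weight \texorpdfstring{\( \aleph_2 \)}{aleph2}}\label{sec:CH}

For completeness we give the proof of Proposition~\ref{prop:CH}.
The argument is that of~\cite{vNS,Mo}; see also~\cite[\S 535]{Fr}, and~\cite{Ge} for its algebraic form and for the reason why it stops at \( \aleph_2 \).

Assume \( \CH \), and let \( \nu \) be a nonzero Radon submeasure with domain \( \Sigma \) on a space with a base of size at most \( \aleph_2 \).
Let \( \mathbb{A} \) be the quotient of \( \Sigma \) by the null sets.
Every measurable set can be approximated in submeasure by finite unions of basic open sets, so \( |\mathbb{A}| \leq \aleph_2^{\aleph_0} = \aleph_2 \).

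Call a subalgebra \( \mathbb{B} \) of \( \mathbb{A} \) \markdef{tame} if \( \setof{b \in \mathbb{B}}{b \leq a} \) has a countable cofinal subset for every \( a \in \mathbb{A} \).
Tameness holds in the following cases.
\begin{itemize}[leftmargin=2pc]
\item A subalgebra closed under countable joins is tame, by the countable chain condition.
\item The union of an increasing \( \omega \)-sequence of tame subalgebras is tame.
\item If \( \mathbb{B} \) is tame, so is the algebra generated by \( \mathbb{B} \) and one element \( c \).
Indeed \( (b \wedge c) \vee (b' \wedge \neg c) \leq a \) holds exactly when \( b \leq a \vee \neg c \) and \( b' \leq a \vee c \).
\end{itemize}
Hence tameness survives the addition of countably many generators.

By \( \CH \), we can write \( \mathbb{A} \) as the union of a continuous chain \( (\mathbb{A}_\alpha)_{\alpha < \omega_2} \) of subalgebras of size at most \( \aleph_1 \), where \( \mathbb{A}_0 \) is trivial and each \( \mathbb{A}_{\alpha+1} \) is closed under countable joins.
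Every \( \mathbb{A}_\alpha \) is tame, since it is either closed under countable joins or the union of an increasing \( \omega \)-sequence of subalgebras that are.
List each \( \mathbb{A}_{\alpha+1} \) in order type \( \omega_1 \), with repetitions, and concatenate the lists.
This gives an enumeration \( (a_\xi)_{\xi < \omega_2} \) of \( \mathbb{A} \) in which each initial segment generates a tame subalgebra \( \mathbb{B}_\xi \).

We define by recursion a homomorphism \( \theta \colon \mathbb{A} \to \Sigma \) such that \( \theta(a) \in a \) for all \( a \), taking unions at limit stages.
Suppose \( \theta \) is defined on \( \mathbb{B}_\xi \).
Let \( (b_n)_n \) and \( (b'_n)_n \) be cofinal among the elements of \( \mathbb{B}_\xi \) below \( a_\xi \) and below \( \neg a_\xi \), respectively.
Choose \( E \in a_\xi \) and put
\[
E' = \Bigl( E \cup \bigcup_n \theta(b_n) \Bigr) \setminus \bigcup_n \theta(b'_n) .
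\]
Then \( E' \in a_\xi \).
For \( b \in \mathbb{B}_\xi \), the set \( \theta(b) \) is contained in \( E' \) if \( b \leq a_\xi \), and is disjoint from \( E' \) if \( b \leq \neg a_\xi \).
Therefore
\[
\theta\bigl( (b \wedge a_\xi) \vee (b' \wedge \neg a_\xi) \bigr) = \bigl( \theta(b) \cap E' \bigr) \cup \bigl( \theta(b') \setminus E' \bigr) \qquad (b,b' \in \mathbb{B}_\xi)
\]
is a well defined extension of \( \theta \) to \( \mathbb{B}_{\xi+1} \).
Composing the resulting homomorphism with the quotient map \( \Sigma \to \mathbb{A} \) gives a lifting.
\qed

\end{document}
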